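# Fully Dynamic $(1+\varepsilon)$-Approximate Maximum Flow in Subpolynomial Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic algorithm that maintains a $(1+\varepsilon)$-approximation of the maximum $s$–$t$ flow value, and a corresponding cut, in an undirected unit-capacity graph under edge insertions and deletions. Its worst-case update time is $O(n^\delta)$ for all fixed $\varepsilon,\delta>0$. The best previous approximation at this update time was polylogarithmic. The main ingredient is a new structural theorem: every graph whose terminals have total degree $C$ has a vertex cut sparsifier of quality $1+\varepsilon$ with $C^{1+o(1)}$ edges. The previous bound was $O(C^3)$.

## 1. Introduction

### 1.1 Previous results

Let $G$ be an undirected $n$-vertex graph undergoing edge insertions and deletions. Let $\lambda(s,t)$ be the maximum $s$–$t$ flow value, which equals the minimum $s$–$t$ cut size. The best known fully dynamic bounds are as follows.

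| Approximation | Time per operation | Source |
|---|---|---|
| $1+\varepsilon$ | $\tilde O(n)$ | recomputation on a dynamic edge sparsifier [1, 2] |
| $\tilde O(\log n)$ | $\tilde O(n^{2/3})$ | Chen et al. [3] |
| $(\log n)^{O(1/\delta)}$ | $\tilde O(n^\delta)$ | Goranci, Henzinger, Kiss, Momeni, Zöcklein [4] |
| $n^{o(1)}$ | $n^{o(1)}$ | expander hierarchies [5, 6] |
| exact, if $\lambda\le(\log n)^{o(1)}$ | $n^{o(1)}$ | Jin and Sun [7] |

A $(1+\varepsilon)$-approximation in subpolynomial update time was known for insertions only [8] or deletions only [6]; see [9] for a recent account. To our knowledge, no fully dynamic algorithm achieved a constant approximation in time $n^{1-\Omega(1)}$, even for unit capacities and a fixed pair $s,t$.

A *vertex cut sparsifier* of quality $a$ preserves, within a factor $a$, the minimum cut for every bipartition of a given terminal set. For terminals of total degree $C$, Chuzhoy [10] obtained constant quality with size $O(C^3)$. Kratsch and Wahlström [11] obtained quality $1$ with the same size. We know of no smaller bound for quality $1+\varepsilon$ in general graphs.

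### 1.2 New results

**Theorem 1.** *Fix $\varepsilon,\delta>0$. Let $G$ be an undirected unit-capacity multigraph on $n$ vertices, with $m$ edges initially and $\mathrm{poly}(n)$ edges at all times. There is a deterministic data structure with preprocessing time $O((n+m)n^\delta)$ and worst-case time $O(n^\delta)$ per edge insertion or deletion that does the following.*

*(a) For a fixed pair $s,t$, it maintains a $(1\pm\varepsilon)$-approximation of $\lambda(s,t)$ and an $s$–$t$ cut with at most $(1+\varepsilon)\lambda(s,t)$ edges. It reports the side of any vertex in polylogarithmic time.*

*(b) For any queried pair $u,v$, it returns a $(1+\varepsilon)$-approximation of $\lambda(u,v)$ in time $O((1+\lambda(u,v))n^\delta)$.*

The hidden constants are computable from $\varepsilon$ and $\delta$. Letting both tend to zero slowly gives approximation $1+o(1)$ with update time $n^{o(1)}$.

**Theorem 2.** *Fix $\varepsilon,\delta>0$. Every undirected graph with capacities at least $1$, and with terminals of total incident capacity $C$, can be contracted to a vertex cut sparsifier of quality $1+\varepsilon$ with $O(C^{1+\delta})$ edges. For a unit-capacity graph with $m$ edges, such a sparsifier with $O(Cm^\delta)$ edges can be computed deterministically in time $O(m^{1+\delta})$.*

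**Corollary 3.** *In the setting of Theorem 1, a randomized data structure answers $(1\pm\varepsilon)$-approximate queries for all pairs, with high probability, in amortized time $O(n^{1/2+\delta})$ per update and query.*

These results have three limitations. Unlike [3, 4, 6], the dynamic algorithm handles integer capacities only as parallel edges. Subpolynomial query time for arbitrary pairs of large connectivity remains open. Finally, the constants are enormous.

### 1.3 Ideas and credit

The volume of a ball can grow by only a factor $O(m)$ over all scales. So among $\Theta(\delta\log m)$ consecutive scales there is one at which most vertices see bounded growth. We partition the graph at that scale so that most of the boundary of each part lies near *constantly many* portals.

Multiplicative weights, as used by Räcke [12] and Madry [13], turn this metric fact into a statement about all cuts. To bound the width we repeatedly lengthen congested edges, in the spirit of length-constrained expander decompositions [14]. Each part then behaves like a graph with constantly many terminals, and we keep a minimum cut for each of their bipartitions, as in mimicking networks [15].

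For updates we use trimming [16] and boundary-linked expanders [5], but only to localize errors. The new step is a local diffusion, modelled on inverse mean curvature flow [17]. It lets us join a rebuilt region to the old sparsifier at a loss of $1+O(\varepsilon)$. The final scheduling follows [18, 7], and the lazy recomputation follows [19].

## 2. Preliminaries

Graphs are undirected unit-capacity multigraphs. We write $\partial_GS$ for the edges with exactly one end in $S$, and $e(A,A')$ for the number of edges between disjoint sets. The number of edges of $F$ at $v$ is $\deg_F(v)$. *Weights* are nonnegative functions on vertices, extended to sets by summation. For a partition $\Pi$, the edges between different parts form $\partial\Pi$, and $G/\Pi$ is the quotient without loops.

Throughout, $M$ bounds the size and total weight of every graph that occurs, and
$$K=\lceil M^\gamma\rceil$$
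for a constant $\gamma\in(0,1)$. We take $M$ large enough that $K$ exceeds every constant and every $M^{o(1)}$ factor below. The notation $O(\cdot)$ may depend on all fixed parameters, while $O_\gamma(\cdot)$ depends only on $\gamma$. An $O(1)$ in an exponent is always an absolute constant.

A graph is **$\kappa$-linked** for $\mu$ if $\min(\mu(S),\mu(V\setminus S))\le\kappa|\partial S|$ for all $S$.

A partition $\Pi$ is a **$(\mu,\varepsilon)$-rounding** if for every $S\subseteq V$ there is a union of parts $S'$ with
$$|\partial S'|+\mu(S\triangle S')\le(1+\varepsilon)|\partial S|.$$
Rounding a set several times in succession multiplies the factors $1+\varepsilon$. The partition is **$\kappa$-spread** if every $D\subseteq V$ contains both ends of at most $\kappa(\mu(D)+|\partial D|)$ edges of $\partial\Pi$.

**Lemma 4 (patching).** *Let $H$ be a subgraph of $G$ with vertex set $Z$, and let $d(v)$ count the edges of $G$ at $v$ that are not in $H$. Let $\Pi$ be a $(\mu+d,\varepsilon)$-rounding of $H$. Then every $S$ can be changed inside $Z$ to a set $S'$ such that $S'\cap Z$ is a union of parts and*
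$$|\partial_GS'|+\mu(S\triangle S')\le|\partial_GS|+\varepsilon|\partial_H(S\cap Z)|.$$

*Proof.* Round $S\cap Z$ in $H$. An edge outside $H$ can enter the cut only if one of its ends changes side, and $d$ pays for this. ∎

We use the following known deterministic algorithms.

* **(B1)** Exact integral maximum flow with polynomially bounded capacities takes time $m^{1+o(1)}$ [20]. In particular, we can minimize $|\partial S|$ plus an additive function of $S$.
* **(B2)** Let $\mu$ have a polynomially bounded common denominator. In time $O(mK)$ one can partition $V$, cutting at most $\mu(V)/K$ edges, into parts that induce $K^2$-linked graphs for $\mu$ [21, Corollary 2.5].
* **(B3)** There is an integer $\Gamma=O_\gamma(1)$, $\Gamma\ge8$, with the following property. For any $r$, in time $O(mK)$ one can find vertex sets of diameter at most $\Gamma r$, with each vertex in at most $K$ of them, and assign to each vertex a set containing its $r$-ball [22].
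* **(B4)** There is a fully dynamic $O_\gamma(1)$-approximate distance oracle for polynomially bounded positive integer lengths. It has preprocessing time $O(mK)$ and time $O(K)$ per operation. It reports an $O_\gamma(1)$-approximate shortest path in additional time linear in the path's number of edges [23].
* **(B5)** On any number of vertices, one can construct in linear time a multigraph of absolutely bounded degree that is $1$-linked for $\mu\equiv1$. Take an explicit expander [24] and repeat its edges.

## 3. Two local procedures

Here the graph is given by adjacency lists, and $\beta$ by a list of its nonzero values. Write $\|\beta\|=\beta(V)+|\operatorname{supp}\beta|$.

**Lemma 5 (diffusion).** *Fix $c\in(0,1]$. Let $1/\theta$ be a positive integer, and let $\beta$ and $\pi\ge\theta\deg$ be weights. In time $\|\beta\|(K/\theta)^{O(1)}$ one can compute $h:V\to[0,1]$ with the properties below. Call an edge $uv$ steep if $|h(u)-h(v)|\ge\theta$, and put*
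$$\nu(v)=\beta(v)\,\mathbf 1[h(v)<1]+\sum_{uv\in E}(h(u)-h(v))_+ .$$

1. $\pi(\operatorname{supp}h)+\sum_{uv\in E}|h(u)-h(v)|\le4e^{2/c}\beta(V)$.
2. *For all $D$, $\ \nu(D)\le2\pi(D)+c|\partial D|$.*
3. *If $P=\{h>t\}$ with $0\le t<1$, and $D\subseteq V\setminus P$, then $\beta(D)+c\,e_{\rm steep}(P,D)\le\pi(D)+c|\partial_{G-P}D|$.*

*Proof.* Let $\varphi(z)=c\max(-1,\min(1,z/\theta))$, and define
$$\mathrm{in}(v)=\sum_{uv\in E}\varphi(h(u)-h(v)),$$
$$\mathrm{ex}(v)=\beta(v)+\mathrm{in}(v)+\sum_{uv\in E}(h(u)-h(v)-\theta)_+ .$$
Start from $h=0$. While some $v$ has $h(v)<1$ and $\mathrm{ex}(v)>\pi(v)$, raise $h(v)$ by $\theta^2/2$.

The function $\varphi(z)+(z-\theta)_+$ is nondecreasing and $(1/\theta)$-Lipschitz. So a raise lowers $\mathrm{ex}(v)$ by at most $\theta\deg(v)/2\le\pi(v)/2$, and it lowers no other value of $\mathrm{ex}$. Hence $\mathrm{ex}\ge\pi/2$ on $\operatorname{supp}h$ at all times.

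Let $\psi=e^{2h/c}$ on $\operatorname{supp}h$ and $\psi=0$ elsewhere. Then $\sum_v\psi(v)\mathrm{ex}(v)\ge\pi(\operatorname{supp}h)/2$. An edge $uv$ with $z=h(u)-h(v)>0$ contributes
$$-\psi(u)\varphi(z)+\psi(v)\big(\varphi(z)+(z-\theta)_+\big)$$
to this sum. If $z\le\theta$, the contribution is nonpositive. If $z>\theta$, put $w=e^{2h(v)/c}\ge\max(1,\psi(v))$. Since $\psi(u)\ge w(1+2z/c)$, the contribution is at most $-w(c+2z)+w(c+z)\le-z$. Therefore
$$\pi(\operatorname{supp}h)/2+\sum_{z>\theta}z\le e^{2/c}\beta(V).$$
The remaining differences $z$ sum to at most $\theta\deg(\operatorname{supp}h)\le\pi(\operatorname{supp}h)$. This proves item 1. It also gives the running time, since each vertex is raised at most $2/\theta^2$ times.

At termination, a vertex with $h(v)<1$ satisfies $\nu(v)+\mathrm{in}(v)\le\mathrm{ex}(v)+\theta\deg(v)\le2\pi(v)$. A vertex with $h(v)=1$ has $\nu(v)=0$ and $\mathrm{in}(v)\le0$. Since $\varphi$ is odd, $\mathrm{in}(D)\ge-c|\partial D|$. Summing over $D$ proves item 2.

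For item 3, sum $\beta+\mathrm{in}\le\pi$ over $D$. Every edge from $P$ contributes nonnegatively to $\mathrm{in}(D)$, and every steep one contributes $c$. ∎

**Lemma 6 (trimming).** *Let $b,\kappa\ge1$, and let $G$ be $\kappa$-linked for $\mu\ge\deg/b$. Let $B\subseteq E$ and $\beta\ge\deg_B$. In time $\|\beta\|(b\kappa K)^{O(1)}$ one can find $P\subseteq V$ with*
$$\mu(P)/\kappa+|\partial_GP|=O_\gamma(\beta(V))$$
*such that, for $G'=(G-B)-P$, every $D\subseteq V\setminus P$ with $\mu(D)\le\mu(V)/2$ satisfies*
$$\beta(D)+|\partial_GD|=O_\gamma(|\partial_{G'}D|).$$

*Proof.* Put $I=\lceil1/\gamma\rceil+1$, $\alpha=2^I$, $\pi=\mu/(2\alpha\kappa)$ and $\theta=1/\lceil2\alpha\kappa bK^2\rceil$. Start with $G_1=G-B$ and $\beta_1=\beta$.

In round $i\le I$, apply Lemma 5 to $G_i$ and $\beta_i$ with $c=1$. For uniform $t\in[0,1)$, the set $P_i=\{h>t\}$ has $O(\beta_i(V))$ boundary edges in expectation. The expected number of non-steep ones is at most $\theta\deg(\operatorname{supp}h)=O(\beta_i(V)/K^2)$. By a sweep, choose $t$ for which both counts are at most three times their expectations.

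Let $G_{i+1}=G_i-P_i$, and let $\beta_{i+1}(v)$ count the non-steep edges from $v$ to $P_i$. Then $\beta_{i+1}$ is integral and $\beta_{i+1}(V)\le\beta_i(V)/K$, so $\beta_{I+1}=0$. The set $P=\bigcup_iP_i$ satisfies the stated size bounds.

Fix $D$ as in the statement. Put $z=\pi(D)+|\partial_{G'}D|$ and $y_i=\beta_i(D)+e(D,P_{\ge i})$, counting edges in $G-B$. Item 3 of Lemma 5 gives
$$\beta_i(D)+e(D,P_i)-\beta_{i+1}(D)\le z+e(D,P_{>i}).$$
Thus $y_i\le z+2y_{i+1}$, and
$$y_1\le\alpha z=\alpha|\partial_{G'}D|+\mu(D)/(2\kappa).$$
Also $\mu(D)/\kappa\le|\partial_GD|\le|\partial_{G'}D|+y_1$. Together these give $y_1\le(2\alpha+1)|\partial_{G'}D|$, which proves the lemma. ∎

## 4. The static sparsifier

### 4.1 Partitions with constantly many portals

**Lemma 7.** *Let $H$ have $m$ edges, and let $\rho\le M$ be a positive integer. In time $mK^{O(1)}$ one can compute a partition $\mathcal Q$ and a portal $p(v)\in V$ for each vertex $v$ such that:*

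*(a) $p$ takes $O(1)$ values on each part, and $\operatorname{dist}(v,p(v))\le\rho K^4$;*

*(b) $\sum_v\deg_{\partial\mathcal Q}(v)\,\big(\rho+\operatorname{dist}(v,p(v))\big)\le\varepsilon m$;*

*(c) each $e\in\partial\mathcal Q$ lies on a path $P_e$ with $\rho$ edges, and no edge lies on more than $K$ of these paths.*

*Proof.* Isolated vertices are their own parts and portals, so ignore them. Write $\mathsf B(v,r)$ for balls in $H$, and $\operatorname{vol}$ for sums of degrees.

**Scales.** Let $r_i=\rho K\Gamma^i$ and $J=\lfloor\log_\Gamma K\rfloor$. For $0\le i\le3J$, use (B3) to compute numbers $N_i(v)$ with
$$\operatorname{vol}\mathsf B(v,r_i)\le N_i(v)\le\operatorname{vol}\mathsf B(v,r_{i+1}).$$
They are nondecreasing in $i$, lie in $[1,2M]$, and satisfy
$$\operatorname{dist}(x,z)\le r_{i+1}\ \Longrightarrow\ N_i(x)\le N_{i+2}(z).\tag{1}$$

Call $v$ *$A$-doubling at $i$* if $N_{i+1}(v)\le AN_{i-1}(v)$. This implies $\operatorname{vol}\mathsf B(v,8r_i)\le A\operatorname{vol}\mathsf B(v,r_i)$. Since $J=\Omega_\gamma(\log M)$, there is $A_0=O_\gamma(1)$ such that every vertex is $A_0$-doubling at some $i\in[1,J]$.

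We will choose constants $A\ge A_0$, $d$ and $q$, in this order. For $j\in[2J,3J-3]$, let
$$W_1=\{z:N_{j+3}(z)>AN_{j-3}(z)\},\qquad W_2=\{z:N_{j+3}(z)>qN_{j-d-2}(z)\}.$$
For constant $a$, telescoping gives $\sum_j\log(N_{j+3}(z)/N_{j-a}(z))\le(a+3)\log(2M)$. By averaging, we can fix $j$ with
$$\operatorname{vol}W_1=O_\gamma(m/\log A),\qquad\operatorname{vol}W_2=O_\gamma(dm/\log q).$$

Call $v$ *large* if it is $A$-doubling at $j$, and then set $r(v)=r_j$. Otherwise $v$ is *small*, and $r(v)=r_i$ for an $i\in[1,J]$ at which it is $A_0$-doubling. By (1), $\mathsf B(v,r(v))\subseteq W_1$ for every small $v$.

**The partition.** Scan the vertices by nonincreasing radius. Make $x$ a center unless it lies within $2r(y)$ of an earlier center $y$. The balls $\mathsf B(x,r(x))$ of the centers are disjoint.

For a center $x$ of radius $r$, compute a set $Y_x$ of minimum boundary with $\mathsf B(x,2r)\subseteq Y_x\subseteq\mathsf B(x,3r)$. Comparison with the intermediate balls gives
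$$r\,|\partial Y_x|\le\operatorname{vol}\mathsf B(x,3r)\le A\operatorname{vol}\mathsf B(x,r),\tag{2}$$
with $A_0$ in place of $A$ if $x$ is small. The part of $x$ is $Y_x$ minus all earlier parts. These parts cover $V$. An edge between two parts lies in $\partial Y_x$ for the earlier center $x$, which we call its *owner*.

By Menger's theorem, the edges of $\partial Y_x$ lie on distinct edge-disjoint paths from $\mathsf B(x,2r)$ to $V\setminus\mathsf B(x,3r)$. Each path has more than $r$ edges, all incident to $\mathsf B(x,3r)$.

A vertex lies in $\mathsf B(x,3r)$ for at most $A$ centers $x$ of radius $r$. Indeed, their $r$-balls are disjoint, and all lie in the $7r$-ball of the center whose $r$-ball has least volume. So each edge lies on at most $2A$ Menger paths for each radius, and on at most $2A(J+1)\le K$ in total. Taking subpaths proves (c).

**Portals.** Call $v$ *rich* if $N_{j+1}(v)\le qN_{j-d}(v)$. In the part of a large center $x$, choose a maximal set of rich vertices at pairwise distance more than $2r_{j-d+1}$. Their $r_{j-d+1}$-balls are disjoint subsets of $\mathsf B(x,4r_j)$. Each has volume at least $N_{j+1}(v)/q\ge\operatorname{vol}\mathsf B(x,4r_j)/q$. So at most $q$ vertices are chosen.

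The portal of a rich vertex in such a part is the nearest chosen vertex. Every other vertex uses the center of its part. This gives (a). All searches and flow computations for $x$ stay within $\mathsf B(x,8r(x))$, and these balls have total volume $O(m)$. This gives the running time.

**Proof of (b).** By (2), $|\partial\mathcal Q|\le2Am/r_1$, so the terms $\rho$ contribute $O(m/K)$. The distance terms fall into three classes.

* *Ends of edges with a small owner $x$.* Each costs at most $3r(x)$. By (2), the total is at most $6A_0\operatorname{vol}W_1$.
* *Ends of edges with a large owner, where the end is rich or lies in the part of a small center.* There are at most $2Am/r_j$ such edges, and each end costs at most $3r_{j-d+1}$. The total is at most $12A\Gamma^{1-d}m$.
* *All other ends.* Such an end $v$ costs at most $3r_j$. It is not rich, so (1) gives $\mathsf B(v,r_{j-d-1})\subseteq W_2$. The Menger path of its edge therefore has at least $r_{j-d-1}$ edges inside $W_2$. So there are at most $2A\operatorname{vol}(W_2)/r_{j-d-1}$ such edges, and the total is at most $12A\Gamma^{d+1}\operatorname{vol}W_2$.

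Choose $A$, then $d$, then $q$ to make each total at most $\varepsilon m/4$. ∎

### 4.2 From distances to cuts

A *token* is an object placed at a vertex. Given disjoint groups of tokens, define
$$\operatorname{err}(S)=\sum_{\text{groups }A}\min(|A\cap S|,|A\setminus S|),$$
where $A\cap S$ denotes the tokens of $A$ located in $S$.

**Lemma 8.** *Let $G$ have $m$ edges and $k\ge1$ input tokens. In time $(m+k)K^{O(1)}$ one can compute:*

* *a partition $\mathcal Q$ with $|\partial\mathcal Q|\le kK^{O(1)}$, with a new boundary token at each end of each edge of $\partial\mathcal Q$;*
* *a grouping of all but at most $k/K$ of the input and boundary tokens, with each group inside one part and $O(1)$ groups per part;*
* *a vector $x\in\mathbb Z_{\ge0}^E$ with $\|x\|_1\le\varepsilon m$ and $\|x\|_\infty\le K^{O(1)}$, such that $\operatorname{err}(S)\le x(\partial S)$ for all $S$.*

*Proof.* If $m<kK^5$, take singleton parts, one group per vertex, and $x=0$. Otherwise put
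$$\rho=\lfloor m/(kK^5)\rfloor,\qquad\omega=K^{22},\qquad I=\lceil1/\gamma\rceil,\qquad\Lambda=6I+3.$$
Note that $m/\rho\le2kK^5$.

We make a sequence of *attempts*. Edge lengths $\ell$ start at $1$, only increase, and carry over between attempts. Let $\Delta=\sum_e(\ell(e)-1)$. We will see that $\Delta\le m/K^{10}$ throughout.

**One attempt.** Subdivide each edge $e$ into $\ell(e)$ edges. Apply Lemma 7 with a small accuracy $\varepsilon'$, and restrict the partition to $V(G)$.

An input token takes the portal of its vertex. For a boundary token at the end $u$ of $e$, walk from $u$ along $e$ to the first cut sub-edge. The token takes the portal of that sub-edge's near end, and the path that Lemma 7(c) assigns to the sub-edge. Group the tokens by part and portal.

For a token $a$, let $r(a)$ be $\rho$ plus the distance to its portal. By Lemma 7,
$$\sum_ar(a)\le\varepsilon'(m+\Delta)+2\Delta+2k\rho K^4\le3\varepsilon'm.$$
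In particular, there are at most $m/\rho\le2kK^5$ tokens.

Put an expander from (B5) on each group, and call its edges *pairs*. For a pair $aa'$, let $r_{aa'}$ be the least power of two that is at least $r(a)+r(a')$. At the start of the attempt, $\operatorname{dist}(a,a')\le r_{aa'}$.

Process the pairs one at a time, using (B4) with the current lengths. Either the oracle certifies $\operatorname{dist}(a,a')>\Lambda r_{aa'}$, and the pair *fails*, or we route the pair along a simple path of length $O_\gamma(r_{aa'})$. Double $\ell(e)$ after every $\omega$ uses of $e$ in this attempt. The attempt *succeeds* if at most $k/K^2$ pairs fail.

The path lengths, measured at routing time, sum to $O_\gamma(\varepsilon'm)\le m$. A doubling of $e$ raises $\Delta$ by $\ell(e)$ and follows $\omega$ uses at that length. So an attempt raises $\Delta$ by at most $m/\omega$, and $\Delta\le m/K^{10}$ during the first $K^{12}$ attempts. Each attempt takes time $mK^{O(1)}$ and uses each edge at most $\omega\log_2(4m)$ times.

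**Failures shrink balls.** We show that one of the first $K^{12}$ attempts succeeds. Let $\mathsf B_0$ and $\mathsf B_1$ denote balls in $G$ at the start and end of an attempt. Say that $w$ *shrinks* in the attempt if
$$|\mathsf B_0(w,t)|\ge(1+1/K)|\mathsf B_1(w,t)|$$
for some $t=i2^j$ with integers $1\le i\le\Lambda$ and $1\le2^j\le2m$. There are $O(\log M)$ such radii, and balls never grow. So each vertex shrinks in $O(K\log^2M)\le K^2$ attempts.

Call a token *flagged* if every vertex within end-of-attempt distance $2\rho$ of it shrinks. We claim that every failed pair $aa'$ contains a flagged token.

Put $r=r_{aa'}\ge2\rho$, $f_i=|\mathsf B_1(a,3ir)|$ and $g_i=|\mathsf B_1(a',3ir)|$. Since $K^I\ge M$, some $0\le i\le I$ has $\max(f_{i+1},g_{i+1})\le K\max(f_i,g_i)$. By symmetry, assume $f_{i+1}\le Kg_i$.

Take $w\in\mathsf B_1(a,r)$ and $t=(3i+2)r$. The ball $\mathsf B_1(w,t)$ lies in $\mathsf B_1(a,3(i+1)r)$, so it has at most $Kg_i$ vertices. It is disjoint from $\mathsf B_1(a',3ir)$ because the pair failed. Both balls lie in $\mathsf B_0(w,t)$, since initially $\operatorname{dist}(w,a')\le2r$. Hence $w$ shrinks, which proves the claim.

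The expanders have bounded degree, so an unsuccessful attempt has at least $2k/K^3$ flagged tokens.

**Counting flagged tokens.** Input tokens are flagged at most $kK^2$ times over all attempts.

For a boundary token $a$, let $E_a$ be the set of edges of $G$ that have a sub-edge on its path. This set is connected and incident to the vertex of $a$. An edge $e$ lies in at most $2+4K\le6K$ sets $E_a$, because either $a$ is a token of $e$, or its path uses one of the two outermost sub-edges of $e$.

Call $a$ *spoiled* if $\sum_{e\in E_a}(\ell(e)-1)\ge\rho/2$ at the end of the attempt. An attempt has at most $12K\Delta/\rho\le k/K^3$ spoiled tokens.

If $a$ is unspoiled, then $|E_a|\ge\rho/2$, and $E_a$ has total length at most $2\rho$. If $a$ is also flagged, then all ends of the edges in $E_a$ shrink. So the number of unspoiled flagged boundary tokens over all attempts is at most
$$\frac{6K\cdot K^2m}{\rho/2}\le24kK^8.$$
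It follows that at most $25K^{11}<K^{12}$ attempts are unsuccessful.

**Output.** Take the successful attempt. Apply Lemma 6 to each group's expander, with $\mu\equiv1$, with $B$ its failed pairs, and with $\beta=\deg_B$. Remove the trimmed tokens from the groups. There are $O(k/K^2)\le k/K$ of them.

For any $S$, the smaller side of a remaining group has size at most $O_\gamma(1)$ times the number of its routed pairs that $S$ separates. The path of each such pair crosses $\partial S$. So we may take $x(e)$ to be $O_\gamma(1)$ times the number of uses of $e$ in this attempt. Then $\|x\|_1=O_\gamma(\varepsilon'm)\le\varepsilon m$ for small $\varepsilon'$. ∎

### 4.3 Roundings with few edges

**Theorem 9.** *For integer weights $\mu$, a $(\mu,\varepsilon)$-rounding $\Pi$ with $|\partial\Pi|\le\mu(V)K^{O(1)}$ can be computed in time $(m+|V|)K^{O(1)}$.*

*Proof.* Let $k=\mu(V)$. If $k=0$, take one part. If $k\ge m$, take singletons. Now assume $0<k<m$.

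**Step 1.** We compute an edge set $X$ and a vector $x\ge0$ with $|X|\le kK^{O(1)}$, $\|x\|_1\le\varepsilon m$ and $\|x\|_\infty\le\omega=K^{O(1)}$. They will satisfy the following: for every $S$ there is $S'$ with
$$\partial S'\subseteq X,\qquad|\partial S'|+\mu(S\triangle S')\le|\partial S|+x(\partial S).\tag{3}$$

Put $\mu(v)$ tokens at each $v$, and apply Lemma 8 with a sufficiently small accuracy. Apply it again with the ungrouped tokens as input, and so on. After $O(1/\gamma)$ rounds every token is grouped.

Let $\mathcal Q$ be the common refinement of the partitions. Split the groups along $\mathcal Q$, which does not increase $\operatorname{err}$. Each part still has $O(1)$ groups. Let $x$ be twice the sum of the vectors, and let $\tau(v)$ count the tokens at $v$. Then $\tau\ge\mu+\deg_{\partial\mathcal Q}$ and $\tau(V)\le kK^{O(1)}$.

Consider a part $Q$ and an assignment $\sigma$ of a side to each of its groups. Compute $S_{Q,\sigma}\subseteq Q$ minimizing its cut size in $G[Q]$ plus the number of tokens on the wrong side according to $\sigma$. The minimum is at most $\tau(Q)$, as the empty set shows. Let $X$ consist of $\partial\mathcal Q$ and all these cuts. There are constantly many assignments per part, so $|X|=O(\tau(V))$.

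Given $S$, let $\sigma$ assign each group its majority side, and let $S'=\bigcup_QS_{Q,\sigma}$. Suppose $S'$ puts $w$ tokens on the wrong side. By minimality,
$$|\partial S'\setminus\partial\mathcal Q|+w\le|\partial S\setminus\partial\mathcal Q|+\operatorname{err}(S).$$
We also have
$$\tau(S\triangle S')\le w+\operatorname{err}(S),\qquad|\partial S'\cap\partial\mathcal Q|\le|\partial S\cap\partial\mathcal Q|+\deg_{\partial\mathcal Q}(S\triangle S').$$
Adding the three inequalities gives $|\partial S'|+\mu(S\triangle S')\le|\partial S|+2\operatorname{err}(S)$, and hence (3).

**Step 2.** Run $N=\lceil\omega\varepsilon^{-1}\log_2m\rceil$ rounds. In round $t$, put
$$y_t(e)=2^{(x_1(e)+\dots+x_{t-1}(e))/\omega},$$
and subdivide $e$ into $\lceil my_t(e)/\|y_t\|_1\rceil$ edges. (Computing these numbers within a factor two changes only constants.) Apply Step 1 to this subdivision, which has at most $2m$ edges.

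Let $X_t$ be the set of edges with a sub-edge in the resulting $X$. Let $x_t(e)$ be the least value of the resulting $x$ on a sub-edge of $e$. Then $(X_t,x_t)$ satisfies (3) in $G$. To see this, extend $S$ to the subdivision by cutting each edge of $\partial S$ at its cheapest sub-edge, apply (3), and restrict to $V$.

We have $\langle y_t,x_t\rangle\le2\varepsilon\|y_t\|_1$. Since $2^z\le1+z$ on $[0,1]$, it follows that $\|y_{t+1}\|_1\le(1+2\varepsilon/\omega)\|y_t\|_1$. So every edge satisfies
$$\sum_tx_t(e)\le\omega\log_2m+3\varepsilon N\le4\varepsilon N.$$
Hence for every $S$ there is a $t$ with $x_t(\partial S)\le4\varepsilon|\partial S|$. The components of $G-\bigcup_tX_t$ therefore form a $(\mu,4\varepsilon)$-rounding. Rescale $\varepsilon$. ∎

**Proof of Theorem 2.** For unit capacities, let $\mu=\deg$ on terminals and $\mu=0$ elsewhere. Apply Theorem 9 with $M=O(m)$ and small $\gamma$. Make each terminal a singleton part, and contract the parts.

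Contraction cannot decrease a terminal minimum cut. Conversely, round a minimum cut $S$ to $S'$, and move each terminal back to its original side. These moves cost at most $\mu(S\triangle S')$. So the quality is $1+\varepsilon$, and there are $O(Cm^\delta)$ edges.

For general capacities, replace each edge of capacity $c\ge1$ by $\lceil c/\varepsilon\rceil$ parallel edges. Up to scaling, this changes cuts by a factor of at most $1+\varepsilon$. By the cut-covering theorem of [11], some set of $O((C/\varepsilon)^3)$ edges contains a minimum cut for every terminal bipartition. Contract all other edges not incident to terminals, apply the unit-capacity result, and rescale $\varepsilon$ and $\delta$. ∎

The dynamic algorithm also needs the retained edges to be spread. From now on $b\ge K$ is an integer, and the weights $\mu$ are multiples of $1/b$.

**Lemma 10.** *A $K^{O(1)}$-spread $(\mu,\varepsilon)$-rounding can be computed in time $(m+|V|)b^{O(1)}$.*

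*Proof.* Apply Theorem 9 with weights $b\mu$ and $b$ copies of each edge. This gives a rounding of $G$ for $\mu$ whose crossing edges $X$ satisfy $|X|\le K_1\mu(V)$, where $K_1=K^{O(1)}$.

Put $g(D)=\mu(D)+|\partial D|$ and $A=2KK_1$. Compute $Z$ minimizing $Ag(Z)-\deg_X(Z)$. Comparison with the empty set gives $g(Z)\le\mu(V)/K$.

Recursively compute a $\kappa'$-spread rounding of $G[Z]$ for the weights $\mu+\deg_{\partial Z}$, whose total is $g(Z)$. Use it on $Z$, and keep the restricted old parts outside $Z$. Once the total weight is zero, a single part suffices, so the depth is $O(1/\gamma)$. By Lemma 4, the result is a rounding with error $O_\gamma(\varepsilon)$. Rescale $\varepsilon$.

It remains to check the spread. Comparing $Z$ with $Z\cup D$ and using submodularity gives
$$0\le\deg_X(D\setminus Z)\le A\big(g(Z\cup D)-g(Z)\big)\le A\big(g(D)-g(D\cap Z)\big).$$
This bounds the crossing edges inside $D\setminus Z$. At most $(\kappa'+1)g(D\cap Z)$ crossing edges inside $D$ have an end in $Z$. So the partition is $\max(A,\kappa'+1)$-spread. ∎

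## 5. Repairing a rounding after a batch of updates

A **$(\kappa,\varepsilon)$-layer** on $G$ consists of:

* a partition of $V$ into *clusters*;
* a set $F$ of *external* edges, containing all edges between clusters;
* weights $\mu\ge\deg_G/b+\deg_F$;
* a partition $\Pi$ refining the clusters.

For each cluster $U$, we require that $(G-F)[U]$ is $\kappa$-linked for $\mu$, and that $\Pi$ restricts to a $\kappa$-spread $(\mu,\varepsilon)$-rounding of this graph.

By Lemma 4, $\Pi$ is then a $(\mu-\deg_F,\varepsilon)$-rounding of $G$. By the spread property, every $R\subseteq V$ satisfies
$$\#\{e\in\partial\Pi:e\text{ has an end in }R\}\le(\kappa+1)\big(\mu(R)+|\partial_{G-F}R|\big).\tag{4}$$

Each vertex stores the names of its cluster and its part, and the quotient $G/\Pi$ is stored explicitly. Isolated vertices of weight zero are implicit singleton clusters. This lets us treat unused part names as isolated vertices of the quotient, so the quotient changes only by edge updates.

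**Lemma 11 (building).** *Given $\mu_0\ge\deg/b$, one can build a $(K^{O(1)},\varepsilon)$-layer with $\mu\ge\mu_0+\deg_F$ and $\mu(V)=O(\mu_0(V))$, in time $\mu_0(V)b^{O(1)}$.*

*Proof.* Apply (B2) to $\mu_0$, and let $F_0$ be the cut edges. In each resulting part $U$, apply Lemma 6 with $B=\emptyset$ and $\beta=\deg_{F_0}/K^2$, obtaining $P_U$.

Make $U\setminus P_U$ a cluster. Declare all edges leaving it external, and add their degrees to $\mu_0$ to obtain its weights. By Lemma 6 and the linkedness of $G[U]$, the cluster is $O(K^2)$-linked for these weights.

Recurse on $G[P]$, where $P=\bigcup_UP_U$, with weights $\mu_0+\deg_{\partial P}$. Their total is $O(|F_0|)\le\mu_0(V)/2$, so the weights and running times sum geometrically. Finally, apply Lemma 10 in every cluster. ∎

**Lemma 12 (updating).** *Consider a $(\kappa,\varepsilon)$-layer with $1\le\kappa\le b$ and $\varepsilon\le1$. Let $B$ be a batch of edge insertions and deletions, let $\beta_0$ be integer weights, and put $k=|B|+\beta_0(V)$.*

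*In time $kb^{O(1)}$ one can turn the layer into a $(\kappa K^{O(1)},O_\gamma(\varepsilon))$-layer on the updated graph, in which $\mu-\deg_F\ge\beta_0$. The quotient changes by at most $k\kappa^2K^{O(1)}$ edge updates.*

*Proof.* **Construction.** Inserted edges become external. Put $\beta=\beta_0+2\deg_B$. Treat each cluster $U$ with $\beta(U)>0$ as follows, writing $H=(G-F)[U]$ for its old graph.

1. Apply Lemma 6 to $H$, its deleted edges, and $\beta$. This gives a set $P$ and a remaining graph $H'$ on $U'=U\setminus P$. Surviving edges between $P$ and $U'$ become external. Put $\beta'=\beta+\deg_{\partial_HP}$ and $\mu'=\mu+\beta'$.
2. Rebuild the surviving part of $H[P]$ by Lemma 11, with $\mu_0=\mu'$.
3. Apply Lemma 5 to $H'$ with source $\beta'$, $c=\varepsilon$, $\pi=\varepsilon\mu$ and $\theta=1/\lceil b/\varepsilon\rceil$. This gives $h$ and $\nu$.
4. Compute a set $Z$ of minimum boundary in $H'$ with $\{h>1/2\}\subseteq Z\subseteq\operatorname{supp}h$.
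5. Keep $U'$ as a cluster, with weights $\mu'$. On $U'\setminus Z$, keep the restricted old parts and their names. On $Z$, use Lemma 10 for $H'[Z]$ with weights $\mu'+\deg_{\partial_{H'}Z}$.

By Lemmas 5 and 6,
$$\mu'(P)=O(\kappa\beta(U)),\qquad|\partial_HP|+\mu'(Z)+|\partial_{H'}Z|=O(\beta(U)).$$
For the last term, compare $Z$ with the level sets $\{h>t\}$, $0\le t\le1/2$. Since $\deg\le b\mu$, the running time is $\beta(U)b^{O(1)}$.

**Linkedness.** Let $D$ be the $\mu$-lighter side of a cut of $U'$. By Lemma 6,
$$\mu'(D)\le(\kappa+1)|\partial_HD|+\beta(D)=O(\kappa|\partial_{H'}D|).$$

**Rounding.** Fix $S\subseteq U'$, and put $z=|\partial_{H'}S|$. Complementing if necessary, assume $\mu(S)\le\mu(U')/2$. Lemma 6 then gives $|\partial_HS|=O_\gamma(z)$. Define
$$\Phi(T)=|\partial_HT|+\mu(T\triangle S)\quad(T\subseteq U),$$
$$\Psi(T)=|\partial_{H'}T|+\mu'(T\triangle S)\quad(T\subseteq U').$$
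We need a union of new parts whose $\Psi$-value is at most $(1+O_\gamma(\varepsilon))z$.

We have $\min\Phi\le\Phi(S)=O_\gamma(z)$. Apply the old rounding to a minimizer of $\Phi$. This gives a union $T$ of old parts with
$$\Phi(T)\le\min\Phi+O_\gamma(\varepsilon z).\tag{5}$$

Let $D=(S\triangle T)\cap U'$. Let $Y=\{h>t\}\subseteq Z$, with $t$ uniform in $[1/2,1)$. Exchange $S$ and $T$ on $U'\setminus Y$, obtaining
$$S_1=S\triangle(D\setminus Y),\qquad T_1=T\triangle(D\setminus Y).$$
We compare $\Psi(S_1)+\Phi(T_1)$ with $z+\Phi(T)$ term by term.

* An edge of $H'$ contributes equally to both sums, unless it joins $Y$ to $D\setminus Y$. In that case its contribution grows by at most $2$.
* The total contribution of the other edges of $H$ grows by at most $\beta'(D\setminus Y)$.
* The weight terms grow by exactly $\beta'(D\setminus Y)$.

Hence
$$\Psi(S_1)+\Phi(T_1)\le z+\Phi(T)+2\big(e_{H'}(Y,D\setminus Y)+\beta'(D\setminus Y)\big).$$
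The expression in parentheses has expectation at most $2\nu(D)$. By item 2 of Lemma 5,
$$\nu(D)\le2\varepsilon\mu(D)+\varepsilon|\partial_{H'}D|\le\varepsilon(2\Phi(T)+z)=O_\gamma(\varepsilon z).$$
Now use (5) and $\Phi(T_1)\ge\min\Phi$. For some $t$, we get $\Psi(S_1)\le(1+O_\gamma(\varepsilon))z$.

The set $S_1$ agrees with $T$ on $U'\setminus Z$. Patching it inside $Z$ by Lemma 4 gives a union of new parts and multiplies $\Psi$ by at most $1+\varepsilon$.

**Spread.** For $D\subseteq U'$, put $g(D)=\mu'(D)+|\partial_{H'}D|$. The old crossing edges inside $D$ number at most $\kappa(\mu(D)+|\partial_HD|)\le\kappa g(D)$.

By Menger's theorem, the edges of $\partial_{H'}Z$ lie on distinct edge-disjoint paths from $\{h>1/2\}$ to $\{h=0\}$. A path that meets $D$ either uses an edge of $\partial_{H'}D$, or lies inside $D$ and contributes at least $1/2$ to $\nu(D)$. So at most $|\partial_{H'}D|+2\nu(D)=O(g(D))$ edges of $\partial_{H'}Z$ have an end in $D$.

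By Lemma 10, it follows that at most $K^{O(1)}g(D)$ new crossing edges lie inside $D\cap Z$. Thus the new partition is $\kappa K^{O(1)}$-spread.

**Changes to the quotient.** Apart from the edges of $B$, the image of an edge changes only if the edge has an end in some $P\cup Z$. Apply (4) with $R=P\cup Z$ to the old layer and to the new one. This gives at most $\kappa^2K^{O(1)}\beta(U)$ changes for the cluster $U$. Finally, $\beta(V)\le4k$. ∎

## 6. The dynamic algorithm

We prove a more general statement, which supplies vertex sparsifiers on demand.

**Theorem 13.** *With the preprocessing and update times of Theorem 1, one can deterministically support the following query. Given integer weights $\beta$ of total $1\le k\le\mathrm{poly}(n)$, return in time $O(kn^\delta)$ the edges of $G/\Pi$, where $\Pi$ is a $(\beta,\varepsilon)$-rounding of the current graph. The part of any vertex can then be found in polylogarithmic time.*

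*Proof.* Let $b=\lceil n^{\delta'}\rceil$, where $\delta'$ is a small absolute constant times $\min(\delta,1)$. Let $L$ be a constant such that $b^L$ always bounds the number of edges. Let $M$ be a sufficiently large polynomial in $n$.

**Towers.** A *tower of height $j$* is a sequence of graphs $G_0=G,G_1,\dots,G_j$. Each $G_i$ with $i<j$ carries a layer whose quotient is $G_{i+1}$. We require every layer to be a $(\kappa_j,\varepsilon_j)$-layer, and
$$|E(G_j)|\le\kappa_jb^{L-j}.$$
The graph itself is a tower of height $0$, with $\kappa_0=1$.

Suppose we have a tower of height $j$ and a batch of at most $2b^{L-j}$ updates. Apply Lemma 12 to the layers from the bottom up, using the changes to each quotient as the batch for the next layer. The top graph then has at most $b^{L-j}(\kappa_j^2K^{O(1)})^{j+1}$ edges.

Build a new layer on the top graph by Lemma 11, with $\mu_0=\deg/b$. By (4), its quotient has at most $K^{O(1)}/b$ times as many edges. We obtain a tower of height $j+1$ for the updated graph, with
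$$\kappa_{j+1}=(\kappa_j^2K^{O(1)})^{j+2},\qquad\varepsilon_{j+1}=O_\gamma(\varepsilon_j).$$

Thus $\kappa_{L+1}$ is a power of $K$ whose exponent depends only on $L$. First choose $\gamma$ so small that $\kappa_{L+1}\le b$. Then choose $\varepsilon_0$ so small that $(1+\varepsilon_{L+1})^L\le1+\varepsilon$. With these choices, passing from height $j$ to height $j+1$ takes time $b^{L-j+O(1)}$.

**Scheduling.** Store memory in a persistent balanced search tree. At logarithmic overhead, any computation can then start from any saved version without affecting other computations.

In preprocessing, build towers of all heights using empty batches. This takes time $(n+m)b^{O(1)}$.

For each $j=1,\dots,L$, start a new tower of height $j$ for the current graph every $b^{L-j}$ updates. Derive it from the most recently completed tower of height $j-1$, which is at most $2b^{L-j+1}$ updates old. Spread the work over $b^{L-j}$ updates, starting with the current one.

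This costs $b^{O(1)}=O(n^\delta)$ per update in the worst case. The tower of height $L$ is rebuilt within each update, so it is always current.

**Queries.** Apply Lemma 12 through the tower of height $L$, starting with an empty batch. At each layer, let $\beta_0$ be the image of $\beta$ under the updated contractions below it. This takes time $kb^{O(1)}$ and leaves $kb^{O(1)}$ edges in the top graph.

Each layer is now a rounding for the image of $\beta$, with error at most $\varepsilon_{L+1}$. So their composition is a $(\beta,\varepsilon)$-rounding of $G$. The part of a vertex is found by following $L$ names. ∎

**Proof of Theorem 1(b).** Write $\lambda=\lambda(u,v)$. For $f=1,2,4,\dots$, query Theorem 13 with weight $f$ on both $u$ and $v$. Use (B1) to compute the minimum cut value $c$ between their images, with $c=\infty$ if the images coincide. Stop as soon as $c<f$.

Always $c\ge\lambda$. If $f>(1+\varepsilon)\lambda$, then rounding a minimum cut moves neither $u$ nor $v$. In that case $c\le(1+\varepsilon)\lambda<f$, and the search stops. If it stops earlier, then $c<f\le(1+\varepsilon)\lambda$. So the answer is correct, and the last $f$ is $O(1+\lambda)$. The cut in the quotient defines a cut of $G$ of the same size. Rescale $\delta$ to absorb the cost of (B1). ∎

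**Proof of Theorem 1(a).** Assume $\varepsilon\le1/20$. Compute an initial answer $c_0$ during preprocessing, and divide the updates into phases. Phase $i$ consists of $d_i=\max(1,\lfloor\varepsilon c_{i-1}\rfloor)$ updates.

After the first update of phase $i$, save the current version, and let $\lambda_i$ be its value of $\lambda(s,t)$. Run the query of part (b) on this version, spreading the work over the phase. When it finishes, publish its answer $c_i$ and its cut.

An update changes every cut by at most one edge, so $|\lambda_{i+1}-\lambda_i|\le d_i$. We claim that $d_i\le1+4\varepsilon\lambda_i$, taking $d_0=1$. Indeed, this bound for $i$ gives $\lambda_i\le2(\lambda_{i+1}+1)$, and hence
$$d_{i+1}\le\max(1,2\varepsilon\lambda_i)\le1+4\varepsilon\lambda_{i+1}.$$

It follows that $\lambda_{i+1}\le2c_i+1=O(d_{i+1})$, so the work is $O(n^\delta)$ per update. While answer $i$ is in use, at most $(d_i-1)+(d_{i+1}-1)\le6\varepsilon\lambda_i$ updates have occurred since its version was saved. Both its value and its cut are therefore $(1\pm O(\varepsilon))$-approximate. Rescale $\varepsilon$. ∎

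**Proof of Corollary 3.** Also maintain the structure of [2, Theorem 10.5 of the full version]. It has polylogarithmic amortized update time and returns a $(1\pm\varepsilon)$ cut sparsifier in time $\tilde O(n)$. Every $\lfloor\varepsilon\sqrt n\rfloor$ updates, obtain such a sparsifier and compute its Gomory–Hu tree in time $n^{1+o(1)}$ [25]. Preprocess the tree for path-minimum queries.

For a query, run the search of part (b) while $f\le4\sqrt n$. If it does not stop, then $\lambda(u,v)\ge\sqrt n$. In that case the stored tree gives a $(1\pm O(\varepsilon))$-approximation. Rescale $\varepsilon$. ∎
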